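\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dG}{{^\vee}G}
\newcommand{\dT}{{^\vee}T}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bw}{\mathbf{w}}

\title{Galois periods over strong real forms and over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

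\begin{document}
\maketitle

\begin{abstract}
Prasad conjectured a formula for the Galois periods of representations in generic L-packets. We determine the Galois periods of all irreducible representations, together with all higher Ext groups, in two settings. One is a complex reductive group with its strong real forms. The other is $\GL_N(E)\supset\GL_N(F)$ for a quadratic extension of $p$-adic fields. In both we prove that Koszul duality identifies the functor of periods with the direct image of a rank one local system under base change of Langlands parameters.
\end{abstract}

\section{Introduction}

Suppose $E/F$ is a quadratic extension of local fields of characteristic zero, and $G$ is a connected reductive group over $F$. A \emph{Galois period} of a representation $\pi$ of $G(E)$ is a linear form on $\pi$ which transforms under $G(F)$ by a prescribed character. Prasad conjectured a formula for the number of these periods when $\pi$ lies in a generic L-packet (\cite{Pr}; see also \cite{FLO,BP}). It involves a quadratic character $\omega$, a sum over pure inner forms, and the degree of the base change map from the parameters of a second form $G^{\mathrm{op}}$ of $G$.

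Much less is known for other representations. For the pair $(\GL_N(E),\GL_N(F))$ over a $p$-adic field, the representations with a period have been classified among the generic, unitary and ladder representations (\cite{Ma11,Ma14,Gu}). Over $\C/\mathbb{R}$ they have been classified among the generic and unitary ones (\cite{PWZ}).

Adams, Barbasch and Vogan replaced the set of Langlands parameters by a variety $X$ on which the dual group acts with finitely many orbits, and treated all strong real forms in an inner class at once (\cite{ABV}). Vogan described the $p$-adic analogue of $X$ (\cite{Vo}). Arancibia Robert and Mezo matched the resulting real L-packets with Kaletha's packets over rigid inner twists (\cite{AM,Kal}), so the sums below may be read in either language. In these terms base change is an equivariant morphism
$$\Phi:Y\rightarrow X$$
with $Y$ smooth (Section \ref{spaces}). Over $\mathbb{R}$, a central element $z$ determines a rank one local system $\cL$ on $Y$. In the $p$-adic case we take $\cL$ to be constant. We give $\cL$ degree and weight zero, and put $\cF=R\Phi_*\cL$. An irreducible representation has a parameter $\phi$, which we identify with an orbit in $X$. Let $\IC_\phi$ be its intersection complex, and define
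\begin{equation}\label{mj}
m_j(\phi)=\sum_i\left[\mathrm{Gr}^W_{i+j}\,{^p}H^i(\cF):\IC_\phi\right].
\end{equation}
Here $W$ is the weight filtration, and the brackets denote multiplicity in the underlying perverse sheaf. Our main result is

\begin{thm}\label{main}
\emph{(a)} Suppose $G$ is a connected reductive group over $\mathbb{R}$, and $z$ is a Galois-invariant central element of finite order. For every irreducible admissible representation $\pi$ of $G(\C)$, with parameter $\phi$, and every $j\geq0$,
$$\sum_{\delta^2=z}\dim\Ext^j_{G(\mathbb{R},\delta)}(\pi,\omega)=m_j(\phi).$$
The sum runs over the equivalence classes of strong real forms with square $z$.

\emph{(b)} Suppose $E/F$ is a quadratic extension of $p$-adic fields. For every irreducible smooth representation $\pi$ of $\GL_N(E)$, with parameter $\phi$, and every $j\geq0$,
$$\dim\Ext^j_{\GL_N(F)}(\pi,\C)=m_j(\phi).$$
\end{thm}

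In (a) the Ext groups are the relative Lie algebra Ext groups of the Harish-Chandra module of $\pi$. For $j=0$ they are the spaces of continuous periods, by automatic continuity (\cite{BD}). In (b) they are taken among smooth representations. In particular, $\pi$ has a nonzero $\GL_N(F)$-invariant form if and only if $\IC_\phi$ occurs in $W_i\,{^p}H^i(\cF)$ for some $i$.

The theorem comes from an isomorphism of functors. Let $P_\phi$ be the projective cover of $\pi$ in the category completed at its infinitesimal character or cuspidal support. In both settings, $A=\mathrm{End}(\bigoplus P_\phi)$ is known to be the completed Ext algebra of the complexes $\IC_\phi$. There are then two $A$-modules. The first, $M$, is the space of coinvariants of $\bigoplus P_\phi$ under the subgroups in Theorem \ref{main}, twisted by $\omega$ in case (a). The second is
$$M^\vee=\prod_n\bigoplus_\phi\Hom^n(\IC_\phi,\cF).$$

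\begin{thm}\label{functor}
In both settings $M\cong M^\vee$ as $A$-modules. Consequently, for any representation $\pi$ of finite length in the category, the $j$-th Ext group of Theorem \ref{main} is dual to $\mathrm{Tor}^A_j(\Hom(\bigoplus P_\phi,\pi),M^\vee)$.
\end{thm}

The same idea underlies both proofs. We embed $M$ and $M^\vee$ in a common generic fibre and show that they have the same generators there. Over $\mathbb{R}$ the embedding of $M$ comes from traces on finite-dimensional representations. Over a $p$-adic field it comes from the geometric lemma.

Two consequences deserve mention. First, the numbers in (b) depend only on the multisegment of $\pi$, the way conjugate duality acts on its cuspidal lines, and one sign for each line. They do not otherwise depend on the cuspidal representations or on $E/F$. Second, on an open orbit, and for $z=1$ and $j=0$, part (a) reduces to the degree in Prasad's conjecture (Section \ref{final}). We do not separate the individual terms of the sum in (a), and we do not reduce (\ref{mj}) to a closed formula.

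The expectation that periods correspond to direct images on the spectral side is due to Ben-Zvi, Sakellaridis and Venkatesh (\cite{BZSV}). Related realizations appear in \cite{Ch} for $T^*(G/K)$, and in \cite{Sh} for symplectic periods of Iwahori-spherical representations. Our use of traces is suggested by the geometric model for Hochschild homology in \cite{WW}. Lemma \ref{weights} is an instance of Bondarko's weight complexes (\cite{Bo}).

The paper is arranged in the following way. Section \ref{spaces} defines $\Phi$ and interprets (\ref{mj}). Section \ref{bimod} constructs the common generic fibre over $\mathbb{R}$, and Sections \ref{aut} and \ref{spec} embed the two modules in it. Section \ref{padic} treats $p$-adic fields, independently of Sections \ref{bimod}--\ref{spec}. The theorems are assembled in Section \ref{final}.

\section{Strong real forms and parameter spaces}\label{spaces}

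\subsection{Strong real forms}

In the real case we write $G$ for $G(\C)$. Fix a pinning with maximal torus $T$, and let $\theta$ be the pinned involution in the inner class of the Cartan involutions. Put $X^*=X^*(T)$ and $\fa=X^*\otimes\C$. Let $W$ be the Weyl group, and let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. Put $z_\rho=\exp(2\pi i\rho^\vee)$.

We use the extended group $G\rtimes\langle\delta_q\rangle$ with $\delta_q$ quasisplit and $\delta_q^2=1$, as in \cite{AM}. The classes of strong real forms with square $z$ then correspond to the $G$-conjugacy classes in
$$\mathcal{X}=\{x\in G\theta:x^2=zz_\rho\}$$
(\cite[Section 8]{AT}). Let $U$ be the enveloping algebra of $\mathfrak{g}$. Harish-Chandra modules of the real Lie group $G$ are $U$-bimodules whose adjoint action integrates to $G$. If $\delta$ corresponds to $x$, then the complexified maximal compact subgroup of $G(\mathbb{R},\delta)$ is $K_x=G^x$. Its complexified Lie algebra $\mathfrak{h}_x$ acts on a bimodule by the operators
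$$p\mapsto\xi p-p\,x(\xi),\qquad\xi\in\mathfrak{g}.$$

Push out the simply connected cover of $G_{\mathrm{ad}}$ along the restriction of $\rho$ to its centre, and pull back to $G$. This gives a central extension $\tilde G$ of $G$ by $\{\pm1\}$, on which $\theta$ acts. Prasad's character is the associated connecting map in Galois cohomology. On $K_x$ it is therefore given by $x(\tilde k)=\omega(k)\tilde k$.

\subsection{Parameters over $\mathbb{R}$}

The L-group of $G^{\mathrm{op}}$ is $\dG\rtimes\langle\theta\rangle$, where $\theta$ also denotes the dual pinned involution. The Lie algebra of $\dT$ is $\fa$. We recall some notions from \cite[Chapter 6]{ABV}.

For semisimple $\lambda\in{^\vee}\mathfrak{g}$ put $e(\lambda)=\exp(2\pi i\lambda)$. The \emph{flat} $\Lambda(\lambda)$ is the sum of $\lambda$ and the eigenspaces of $\mathrm{ad}\,\lambda$ with positive integral eigenvalue. The function $e$ is constant on it. Its stabilizer $P(\lambda)$ is a parabolic subgroup of the connected centralizer of $e(\lambda)$, whose Levi factor $L(\lambda)$ is the centralizer of $\lambda$. Let $\mathcal{B}(O)$ be the variety of flats in a semisimple orbit $O$. Put
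\begin{align*}
X(O,O')&=\{(\Lambda,\Lambda')\in\mathcal{B}(O)\times\mathcal{B}(O'):e(\Lambda)=e(\Lambda')\},\\
Y(O)&=\{(y,\Lambda)\in\dG\theta\times\mathcal{B}(O):y^2=e(\Lambda)\}.
\end{align*}
The $\dG$-orbits on $X(O,O')$ have connected stabilizers. They parameterize the irreducible bimodules with left and right infinitesimal characters $O$ and $O'$. The variety $Y(O)$ is the parameter space of $G^{\mathrm{op}}$, and base change is
$$\Phi:Y(O)\rightarrow X(O,\theta O),\qquad\Phi(y,\Lambda)=(\Lambda,y\Lambda).$$
If $O'\neq\theta O$ we put $\cF=0$ on $X(O,O')$.

Let $\dG^J$ be the finite cover of $\dG$ attached to $J=\langle z\rangle$. Its kernel consists of the elements $\exp(2\pi i\gamma)$ with $\gamma\in X^*$. As $\theta(z)=z$, the group $\dG$ acts on $\dG^J\theta$ by conjugation. The locally constant functions on $\dG^J\theta$ satisfying
$$f(\exp(2\pi i\gamma)\tilde y)=\gamma(z)^{-1}f(\tilde y)$$
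form an equivariant local system on $\dG\theta$. Its pullback to $Y(O)$ is $\cL$.

\subsection{Parameters over a $p$-adic field}

Let $\mathcal{C}$ be the set of classes of irreducible cuspidal representations of the groups $\GL_m(E)$, and let $\nu=|\det|$. A \emph{line} is a subset $\tau\nu^{\mathbb{Z}}\subset\mathcal{C}$. Write $\iota\tau$ for the Galois conjugate of the contragredient of $\tau$. A line contains at most one $\iota$-fixed element. We call a representation of $\GL_m(E)$ \emph{distinguished} if it has a nonzero $\GL_m(F)$-invariant form.

Define $\epsilon:\mathcal{C}\rightarrow\{\pm1\}$ to be $-1$ exactly on the lines through $\tau_0$ or $\tau_0\nu^{1/2}$, where $\tau_0=\iota\tau_0$ is not distinguished. We need two known facts.
\begin{itemize}
\item The space of invariant forms on $\tau\in\mathcal{C}$ has dimension at most one, and it vanishes unless $\tau=\iota\tau$ (\cite{Fl}).
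\item For $\tau_0=\iota\tau_0$, the discrete series subquotient of $\tau_0\nu^{1/2}\times\tau_0\nu^{-1/2}$ is distinguished if and only if $\tau_0$ is not (\cite{Kab,AKT,Ma09}).
\end{itemize}

Fix a cuspidal support with $n$ terms. Let $V=\bigoplus V_\tau$, where $\dim V_\tau$ is the multiplicity of $\tau$ in the support. The group $\prod\GL(V_\tau)$ acts on
$$X=\{u\in\mathrm{End}(V):uV_\tau\subset V_{\tau\nu^{-1}}\}.$$
Its orbits are the parameters of the irreducible representations with this support.

Let $Y$ consist of the pairs $(u,b)$ in which $u\in X$ and $b$ is a nondegenerate bilinear form on $V$ with the following properties. It pairs $V_\tau$ only with $V_{\iota\tau}$, it satisfies $b(v',v)=\epsilon(\tau)b(v,v')$ for $v\in V_\tau$, and $u$ is skew-adjoint for it. Put $\Phi(u,b)=u$. The forms $b$ are the conjugate-orthogonal structures on the parameter, so $\Phi$ is base change from a unitary group.

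\subsection{Weights}

From now on all sheaves and cohomology groups are equivariant. We use mixed Hodge modules with cyclotomic coefficients (\cite{Sa,Tu}). The dualizing complex of a variety $X$ is written $\mathbb{D}_X$. A \emph{semisimple complex} is a finite sum of shifts of the $\IC_\phi$. Morphisms between such complexes are taken in $\prod_n\Hom^n$. For a semisimple complex $\cA$ put
$$M^\vee(\cA)=\prod_nH^n(Y,\Phi^!\cA\otimes\cL).$$
By Verdier duality $M^\vee(\bigoplus\IC_\phi)$ is the module $M^\vee$ of the introduction, up to a shift on each component of $Y$.

\begin{lem}\label{weights}
The number $m_j(\phi)$ is the multiplicity of the projective module $\Hom^*(\IC_\phi,\cdot)$ in the $j$-th term of the minimal projective resolution of $M^\vee$.
\end{lem}

\begin{proof}
Shift each $\IC_\phi$ to have weight zero. These complexes are pointwise pure, there are finitely many orbits on $X$ and $Y$, and the cohomology of a classifying space is pure. Stratifying by orbits, we see that $\Hom^n(\IC_\phi,\IC_{\phi'})$ and $\Hom^n(\IC_\phi,\cF)$ are pure of weight $n$.

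The complex $\cF$ has weights $\geq0$. Put $\cF^0=\bigoplus_iW_i\,{^p}H^i(\cF)[-i]$. There is no nonzero morphism from a complex of weights $\leq0$ to one of weights $\geq1$. Hence the inclusions on perverse cohomology lift to a morphism $\cF^0\rightarrow\cF$. Complete it to a triangle $\cF_1\rightarrow\cF^0\rightarrow\cF$. Then
$${^p}H^i(\cF_1)={^p}H^{i-1}(\cF)/W_{i-1},$$
so $\cF_1$ has weights $\geq0$. By purity the connecting maps vanish, and
$$0\rightarrow\Hom^*(\IC_\phi,\cF_1)\rightarrow\Hom^*(\IC_\phi,\cF^0)\rightarrow\Hom^*(\IC_\phi,\cF)\rightarrow0$$
is exact. Its first term is again pure. It lies in the radical of the second, because $\cF_1\rightarrow\cF^0$ vanishes on perverse cohomology. So $\cF^0$ gives the projective cover of $M^\vee$, and we may repeat the argument with $\cF_1$.
\end{proof}

\section{Harish-Chandra bimodules}\label{bimod}

\subsection{Soergel's equivalence}

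Let $Z=\C[\fa]^W$ be the centre of $U$, and let $Z_O$ be its completion at $O$. A \emph{free} bimodule is one of the form $P=V\otimes U$, with $V$ a finite-dimensional $G$-module. Let $\mathcal{P}(O,O')$ be the category of direct summands of the completions $Z_O\otimes_ZP\otimes_ZZ_{O'}$. Its indecomposable objects are the $P_\phi$. We write $\theta P$ for the twist of a bimodule by $\theta$.

Let $\mathrm{Wh}$ denote coinvariants for a $\theta$-invariant nondegenerate character of $\mathfrak{n}^-$. The Kostant--Whittaker reduction $\kappa(P)$ is the $Z$-bimodule of Whittaker vectors in the right module $\mathrm{Wh}(P)$. The functor $\kappa$ is monoidal, commutes with $\theta$, and satisfies
$$\mathrm{Wh}(P\otimes_UN)=\kappa(P)\otimes_Z\mathrm{Wh}(N)$$
(\cite{BF}). Taking for $N$ the universal Verma module, we see that $\kappa(P)\otimes_Z\C[\fa]$ is filtered by the modules $V_\gamma\otimes\C[\fa]$. The left action of $Z$ on these is through $\mu\mapsto\mu+\gamma$. The filtration splits outside finitely many translates of root hyperplanes.

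For a semisimple complex $\cA$ on $X(O,O')$ put $\mathbb{H}(\cA)=\prod_nH^n(\cA)$. This is a $(Z_O,Z_{O'})$-bimodule, since $Z_O$ is the completed cohomology of $\mathcal{B}(O)$.

\begin{thm}[Soergel \cite{So92,So01}]\label{soergel}
The functor $\kappa$ is fully faithful on $\mathcal{P}(O,O')$, the functor $\mathbb{H}$ is fully faithful on semisimple complexes, and $\kappa(P_\phi)\cong\mathbb{H}(\IC_\phi)$.
\end{thm}

For the full faithfulness of $\kappa$ at arbitrary infinitesimal characters, see also \cite{BF}. The last assertion is obtained as follows. After passing to a finite cover of $G$, the two categories are generated by translation bimodules (\cite{BG}) and by closed orbits, respectively. Both functors send these generators to the same rings of invariants, and the indecomposable objects are matched by their supports. We call the bimodules in the common image \emph{Soergel bimodules}.

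A \emph{gallery} is a fibre product $\Gamma=\Gamma_1\cdots\Gamma_n$ of smooth orbit closures $\Gamma_k\subset X(O_{k-1},O_k)$. Let $[\Gamma]$ be the direct image of $\mathbb{D}_\Gamma$ on $X(O_0,O_n)$. Then $\mathbb{H}([\Gamma])$ is the tensor product of the $\mathbb{H}([\Gamma_k])$. By the Bott--Samelson construction, every $\IC_\phi$ is a shifted summand of some $[\Gamma]$.

\subsection{Trace subfunctors}

Let $S=(\dT^\theta)^0$, with Lie algebra $\fs=\fa^\theta$. No root vanishes on $\fs$. The normalizer of $S$ is generated by $\dT$ and $\theta$-fixed representatives of $W^\theta$. Let $\sgn$ be the sign character of the Coxeter group $W^\theta$.

Let $\mathbb{K}$ be the fraction field of $\C[[\fs]]$, and write $h$ for the variable in $\fs$. For a Soergel bimodule $B$ and $\lambda,\lambda'\in\fa$, let $B(\lambda,\lambda')$ be $B\otimes_{Z\otimes Z}\mathbb{K}$, formed along $h\mapsto(\lambda+h,\lambda'+h)$. By the splitting noted above,
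\begin{equation}\label{prod}
(B_1\otimes_ZB_2)(\lambda,\lambda'')=\bigoplus_{\lambda'\in\lambda+X^*}B_1(\lambda,\lambda')\otimes B_2(\lambda',\lambda'').
\end{equation}

Suppose $B$ belongs to $(O,\theta O)$. Define $\cE(B)$ to be the space of families $r(\lambda,a)\in B(\lambda,\theta\lambda)$, indexed by $\lambda\in O\cap\fa$ and $a\in\fs$ with $\lambda-a\in X^*$, such that
\begin{equation}\label{equiv}
r(\lambda,a+(1+\theta)\gamma)=\gamma(z)^{-1}r(\lambda,a),\qquad r(w\lambda,wa)=w\,r(\lambda,a)
\end{equation}
for $\gamma\in X^*$ and $w\in W^\theta$.

These conditions have a geometric meaning. Put $y_a=\exp(\pi ia)\theta$, and let $\tilde y_a$ be the lift given by the same formula in $\dG^J\theta$. Every element of $\dT\theta$ is $\dT$-conjugate to some $y_a$. Conjugation by $\exp(\pi i\gamma)$ carries $\exp(2\pi i\theta\gamma)\tilde y_a$ to $\tilde y_{a+(1+\theta)\gamma}$. Thus (\ref{equiv}) says that $r$ is a section of $B(\lambda,\theta\lambda)\otimes\cL$, equivariant for the normalizer of $S$, over the pairs $(\lambda,y)$ with $y\in\dT\theta$ and $y^2=e(\lambda)$.

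Using (\ref{prod}), define a natural bijection
$$\rot:\cE(B_1\otimes B_2)\rightarrow\cE(B_2\otimes\theta B_1).$$
It moves the component $b_1\otimes b_2$ of $r(\lambda,a)$ with middle index $\lambda'$ to the component $b_2\otimes\theta b_1$ of $(\rot\,r)(\lambda',a)$. A \emph{trace subfunctor} is an additive subfunctor $\cN\subset\cE$ such that $\rot\,\cN(B_1\otimes B_2)=\cN(B_2\otimes\theta B_1)$ for all $B_1$ and $B_2$.

The twisted denominator formula for $\dG$ reads
$$\sum_{w\in W^\theta}\sgn(w)e^{\pi i\langle wa,\rho^\vee\rangle}=e^{\pi i\langle a,\rho^\vee\rangle}\det(1-\mathrm{Ad}(y_a)^{-1}\,|\,{^\vee}\mathfrak{n}).$$
Let $D_a(h)$ be the lowest order term of this function at $a$. Then
\begin{equation}\label{den}
D_{a+(1+\theta)\gamma}=\gamma(z_\rho)D_a,\qquad D_{wa}(wh)=\sgn(w)D_a(h).
\end{equation}
Moreover $D_a$ is a nonzero constant times the product of the positive roots of $S$ in the centralizer of $y_a$.

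When $\theta O=O$, the space $Z_O(\lambda,\theta\lambda)$ is $\mathbb{K}$ if $\theta\lambda=\lambda$ and is zero otherwise. Put
$$\cE_O=\{r\in\cE(Z_O):D_a\,r(\lambda,a)\in\C[[\fs]]\text{ for all }(\lambda,a)\}.$$
Let $\cE^0$ be the smallest trace subfunctor which contains every $\cE_O$. We shall identify both $M$ and $M^\vee$ with $\cE^0$.

\section{Periods of bimodules}\label{aut}

For a bimodule $P$ put
$$M(P)=\bigoplus_x(P\otimes\omega)_{\mathfrak{h}_x,K_x},$$
where $x$ runs over representatives for $\mathcal{X}/G$. Choose lifts $\tilde x\in\tilde G\theta$. The left action of $\zeta\in Z$ on $M(P)$ equals the right action of $\theta\zeta$. The formula $p_1\otimes p_2\mapsto p_2\otimes x(p_1)$ defines a bijection
$$\rot:M(P_1\otimes_UP_2)\rightarrow M(P_2\otimes_U\theta P_1).$$

Let $\cO$ be the space of genuine regular functions on $\tilde G\theta$, and let $I\subset\C[G\theta]$ be the ideal of $\mathcal{X}$. To the class of $v\otimes u\in V\otimes U$ at $x$ we attach the $G$-average of the map $\cO\rightarrow V$ given by $f\mapsto f(u\tilde x)v$. Here $u$ acts as a differential operator.

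\begin{lem}\label{dist}
Suppose $P=V\otimes U$ is free.

\emph{(a)} $H_j(\mathfrak{h}_x,K_x;P\otimes\omega)=0$ for $j>0$.

\emph{(b)} $M(P)$ is finitely generated over $Z$. An element of $Z$ whose symbol is a power of the discriminant acts on it injectively.

\emph{(c)} The map above identifies $M(P)$ with the space of $G$-maps $\cO\rightarrow V$ which vanish on $I^n\cO$ for some $n$.
\end{lem}

\begin{proof}
Filter $U$ by degree. If $x(\xi)=-\xi$, then the corresponding element of $\mathfrak{h}_x$ acts on $\mathrm{gr}\,P$ as multiplication by $2\xi$. The associated graded of the standard complex is therefore the space of $K_x$-invariants in a Koszul resolution of $V\otimes S(\fk_x)\otimes\omega$. This proves (a), and shows that
$$\mathrm{gr}\,M(P)=\bigoplus_x(V\otimes S(\fk_x)\otimes\omega)^{K_x}.$$
Part (b) follows, since $S(\fk_x)^{K_x}$ is finite over $S(\mathfrak{g})^G$ and $\fk_x$ contains regular semisimple elements.

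The variety $\mathcal{X}$ is a finite union of closed orbits. Its normal space at $x$ is $\fk_x$, and $K_x$ acts by $\omega$ on the fibre of $\cO$ at $x$. By Frobenius reciprocity, the $G$-maps $I^n\cO/I^{n+1}\cO\rightarrow V$ form the part of degree $n$ in the displayed space. Our map respects the filtrations and induces this identification. This proves (c).
\end{proof}

The irreducible genuine representations $F_\mu$ of $\tilde G$ are indexed by their infinitesimal characters, which are the strictly dominant $\mu\in X^*$. Fix highest weight vectors, and let $\theta$ permute them. An element $m=(p_x)\in M(P)$ defines a linear form
$$m_\mu(c)=\sum_x\mathrm{tr}(c_{p_x}\circ\tilde x\,|\,F_\mu),\qquad c\in\Hom_{\tilde G}(P\otimes_UF_{\theta\mu},F_\mu),$$
where $c_p(v)=c(p\otimes v)$. For free $P$ these forms determine $m$, by Lemma \ref{dist}(c) and the Peter--Weyl theorem. For $P=U$ and $\theta\mu=\mu$, we regard $m_\mu$ as a number by evaluating it on the identity.

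\begin{lem}\label{unit}
As $m$ runs over $M(U)$, the functions $\mu\mapsto m_\mu$ run over the restrictions of the $\sgn$-equivariant functions on $(X^*)^\theta$ of the form
$$\mu\mapsto\sum_t\mu(t)\,p_t(\mu).$$
Here the $p_t$ are polynomials, and $t\in T/(1-\theta)T$ satisfies $t\theta(t)=zz_\rho$.
\end{lem}

\begin{proof}
The twisted characters of the $F_\mu$ with $\theta\mu=\mu$ form a basis of $\cO^G$. By the twining formula (\cite{Ja}), multiplication by the twisted Weyl denominator sends them to $\sum_{w\in W^\theta}\sgn(w)e^{w\mu}$. This identifies $\cO^G$ with the $\sgn$-equivariant regular functions on $T/(1-\theta)T$, linearly over $\C[G\theta]^G$.

The invariants in the Rees algebra of $I$, and in the Rees module of $\cO$, are finitely generated. So the filtrations $(I^n\cO)^G$ and $(I^G)^n\cO^G$ are cofinal. By Lemma \ref{dist}(c), $M(U)$ thus consists of the $\sgn$-equivariant linear forms supported at the points $t$. Their values on the characters $e^\mu$ are the stated functions.
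\end{proof}

\begin{lem}\label{gen}
Suppose $\cN$ is an additive subfunctor of $M$ on free bimodules which is stable under $\rot$ and contains $M(U)$. Then $\cN=M$.
\end{lem}

\begin{proof}
Let $\Pi$ be the space of $G$-finite linear forms on $\cO$ which vanish on some $I^n\cO$. Then $M(V\otimes U)=(V\otimes\Pi)^G$, and $\cN(V\otimes U)=(V\otimes\Pi')^G$ for a $G$-submodule $\Pi'\subset\Pi$.

In these terms, rotating the factor $V_1$ of $V_1\otimes V_2\otimes U$ is multiplication by the function on $G\theta$ whose value at $g$ is the operator $g:V_1\rightarrow\theta V_1$. Apply this to the product of an element of $\cN(V\otimes U)$ with the identity in $V_1\otimes V_1^*$. It follows that $\Pi'$ is a $\C[G\theta]$-submodule.

By Lemma \ref{unit}, $\Pi'$ has a nonzero element supported on any given orbit in $\mathcal{X}$. Multiplying by elements of $I$, we find such an element which is killed by $I$. On each orbit, $\cO/I\cO$ is an equivariant line bundle, so it has no nonzero proper $G$-stable submodule. Hence $\Pi'$ contains every form killed by $I$. This means that $\cN$ contains the classes of all elements $v\otimes1$. Every element of a free bimodule is the image of such an element under a morphism of free bimodules.
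\end{proof}

By Lemma \ref{dist}(b), $M$ extends by completion to the categories $\mathcal{P}(O,\theta O)$. Through $\kappa$ we view it as a functor on Soergel bimodules.

\begin{prop}\label{autprop}
There is an isomorphism of functors $M\cong\cE^0$.
\end{prop}

\begin{proof}
Call $\mu\in X^*$ \emph{deep} if its pairings with the simple coroots are large relative to the objects at hand. An element $m$ of $M(P)$, for free $P$, is already determined by the $m_\mu$ with $\mu$ deep. Indeed, the other $\mu$ are zeros of a product $\prod_\alpha\prod_{0\leq k\leq k_0}(\langle\mu,\alpha^\vee\rangle-k)$ over all roots, and Lemma \ref{dist}(b) applies to this product.

For deep $\mu'$, the tensor product of $P$ with the Verma module covering $F_{\mu'}$ is a direct sum of Verma modules. It has the same multiplicity spaces as $P\otimes_UF_{\mu'}$. The functor $\mathrm{Wh}$ takes each Verma module to the line spanned by its highest weight vector. It therefore identifies $\Hom_{\tilde G}(P\otimes_UF_{\mu'},F_\mu)^*$ with the fibre of $\kappa(P)$ at $(\mu,\mu')$. This identification is compatible with morphisms, with tensor products and with $\theta$.

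By an \emph{expansion} of $m$ we mean a family $(q_c)_{c\in X^*}$ of the following kind. Each $q_c$ is a section of the pullback of $\kappa(P)$ to $c+\fs$ along $\mu\mapsto(\mu,\theta\mu)$, regular outside finitely many translates of root hyperplanes. The family satisfies
\begin{equation}\label{exp}
q_{c+(1+\theta)\gamma}=\gamma(zz_\rho)q_c,\qquad q_{wc}(w\mu)=\sgn(w)q_c(\mu),
\end{equation}
and $m_\mu=q_\mu(\mu)$ for deep $\mu$. Only finitely many classes of $c$ modulo $(1+\theta)X^*$ can contribute. The deep points of $c+(1+\theta)X^*$ are Zariski dense in $c+\fs$, so an expansion is unique. It determines $m$, by the first paragraph.

The elements $t$ of Lemma \ref{unit} are the characters of $(X^*)^\theta$ which send $(1+\theta)\gamma$ to $\gamma(zz_\rho)$. By finite Fourier inversion, every element of $M(U)$ has an expansion, and the expansions which occur are exactly the polynomial families satisfying (\ref{exp}).

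Morphisms preserve the existence of expansions. So does rotation. To see this, take intertwining maps $a:P_2\otimes F_{\theta\mu}\rightarrow F_{\mu'}$ and $b:P_1\otimes F_{\mu'}\rightarrow F_\mu$. Then
$$\mathrm{tr}(b_{p_1}a_{p_2}\tilde x\,|\,F_\mu)=\mathrm{tr}(a_{p_2}(\theta b)_{x(p_1)}\tilde x\,|\,F_{\mu'}).$$
An expansion of $\rot\,m$ is thus obtained by moving the component $b_1\otimes b_2$ of $q_c(\mu)$ with middle index $\mu+\gamma$ to the component $b_2\otimes\theta b_1$ at $(c+\gamma,\mu+\gamma)$. This operation preserves (\ref{exp}). By Lemma \ref{gen}, every element has an expansion.

Now put
$$r(\lambda,a)=D_a(h)^{-1}\,q_{\lambda-a}(\lambda+h).$$
Equations (\ref{den}) and (\ref{exp}) imply (\ref{equiv}). As completion is flat, we obtain an injective natural transformation $M\rightarrow\cE$. It commutes with $\rot$, because rotation does not change $a=\lambda-c$. Its image is therefore a trace subfunctor. Completing the polynomial families shows that the image of $M(Z_O)$ is $\cE_O$. So the image contains $\cE^0$.

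For the opposite inclusion, apply Lemma \ref{gen} to the subfunctor of elements all of whose completions lie in $\cE^0$.
\end{proof}

\section{The homology of galleries}\label{spec}

We now study $M^\vee$ on $X=X(O,\theta O)$. Write $j_\phi$ for the inclusion of the orbit $\phi$. For a gallery $\Gamma$, the space $M^\vee([\Gamma])$ is the completed Borel--Moore homology, with coefficients in $\cL$, of
$$Y_\Gamma=\{(y,\Lambda_0,\dots,\Lambda_n):(\Lambda_0,\dots,\Lambda_n)\in\Gamma,\ y^2=e(\Lambda_0),\ \Lambda_n=y\Lambda_0\}.$$

\begin{lem}\label{filt}
Suppose $\cA$ is a semisimple complex on $X$.

\emph{(a)} The orbits in $\Phi^{-1}(\phi)$ are open and closed in it. Filtering by supports, $M^\vee(\cA)$ has the completed subquotients
$$H^*(\Phi^{-1}(\phi),\cL)\otimes_{H^*(\phi)}H^*(\phi,j_\phi^!\cA).$$

\emph{(b)} If $\cA'$ is semisimple and supported on $\bar\phi$, then every morphism $j_\phi^*\cA'\rightarrow j_\phi^!\cA$ comes from a morphism $\cA'\rightarrow\cA$.

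\emph{(c)} If $O$ is regular, then every morphism $j_\phi^!\cA\rightarrow\mathbb{D}_\phi$ comes from a morphism $\cA\rightarrow\mathbb{D}_X$.
\end{lem}

\begin{proof}
A nonempty fibre of $\Phi$ is the set of $1$-cocycles of a group of order two with values in the stabilizer of the point. The first cohomology of its Lie algebra vanishes, so the orbits in the fibre are open. The cohomology of each orbit is even. The costalks of an intersection complex on $X$ occur in a single parity. Hence the long exact sequences split, which proves (a). Part (b) follows from parity as well (\cite[Section 2]{JMW}).

By duality, (c) asks that the cohomology of a semisimple complex surject onto its $\dT$-equivariant stalk at a fixed point of the flag variety. It suffices to treat a gallery. Fix its first flat, and choose a regular cocharacter for which the given point attracts only itself. The fibre over this point and the complement of the fibre are both unions of Bia{\l}ynicki-Birula cells. So restriction to the fibre is surjective.
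\end{proof}

We next define a natural transformation
\begin{equation}\label{loc}
M^\vee(\cA)\rightarrow\cE(\mathbb{H}(\cA)).
\end{equation}
The elements $y$ which occur in $Y(O)$ form finitely many conjugacy classes, and each class contains some $y_a$. The torus $S$ is maximal in $K_{y_a}=\dG^{y_a}$. Restrict a class to the fibre over $y_a$, trivialize $\cL$ by $\tilde y_a$, and localize to the $S$-fixed points. These points are the flats $\Lambda(\lambda)$ with $\lambda-a\in X^*$.

The component at $\Lambda(\lambda)$ lies in the localized costalk of $\cA$ at $(\Lambda(\lambda),\Lambda(\theta\lambda))$. Applying localization to the slice of $X$ with first flat $\Lambda(\lambda)$ identifies this costalk with $\mathbb{H}(\cA)(\lambda,\theta\lambda)$. We let $r(\lambda,a)$ be the component so obtained. Equivariance under the normalizer of $S$ gives (\ref{equiv}).

\begin{prop}\label{specprop}
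The map (\ref{loc}) is an isomorphism of $M^\vee$ onto $\cE^0$.
\end{prop}

\begin{proof}
\emph{Step 1. Rotation.} If $\Gamma_1$ ends at the $k$-th flat, then
$$(y,\Lambda_0,\dots,\Lambda_n)\mapsto(y,\Lambda_k,\dots,\Lambda_n,y\Lambda_1,\dots,y\Lambda_k)$$
is an isomorphism $Y_{\Gamma_1\Gamma_2}\cong Y_{\Gamma_2\,\theta\Gamma_1}$. The space $\mathbb{H}([\Gamma])(\lambda,\lambda')$ has a basis of classes of $S$-fixed points. In this basis, (\ref{loc}) records the coefficients of a class at the fixed points of $Y_\Gamma$.

Euler classes are multiplicative in fibre products. So under (\ref{prod}), the class of a concatenation of fixed points is the tensor product of their classes. Our isomorphism therefore induces $\rot$. Passing to summands, we conclude that the image of (\ref{loc}) is a trace subfunctor.

This step allows us to assume in Steps 3 and 4 that $O$ is regular. Choose a regular $O_1$ and a closed orbit $C\subset X(O,O_1)$, with transpose $C^t$. The identity is a shifted summand of $[CC^t]$. So $M^\vee([\Gamma])$ is a summand of $M^\vee([CC^t\Gamma])\cong M^\vee([C^t\Gamma\,\theta C])$.

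\emph{Step 2. The identity.} Let $\theta O=O$, and let $\Gamma$ be the diagonal. For fixed $y$, the flats with $e(\Lambda)=y^2$ and $y\Lambda=\Lambda$ form a smooth projective variety. Its tangent spaces are those of the $K_y$-orbits, so it is a disjoint union of closed orbits. Each orbit in $Y_\Gamma$ therefore contains a point $(y_a,\Lambda(\lambda))$ with $\theta\lambda=\lambda$. This point is unique up to the normalizer of $S$.

Write $y=y_a$. The orbit contributes the products of its fundamental class with those $f\in\C[[\fs]]\otimes\cL_y$ which are invariant under the normalizer of $S$ in $L(\lambda)^y$. For such a class $r(\lambda,a)=f/e_0$, where $e_0$ is the product of the weights of $S$ on the tangent space of $K_y/P(\lambda)^y$. Up to a nonzero constant, $D_a=e_0\Delta$, where $\Delta$ is the product of the positive roots of $L(\lambda)^y$. Hence $r\in\cE_O$.

Conversely, suppose $r\in\cE_O$. Then $D_ar(\lambda,a)$ is a power series which is skew under the Weyl group of $(L(\lambda)^y)^0$. It is thus divisible by $\Delta$. So the image of $M^\vee([\Gamma])$ is exactly $\cE_O$.

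\emph{Step 3. Injectivity.} The space $M^\vee(\mathbb{D}_X)$ is a sum of $K_y$-equivariant cohomology groups of unions of flag varieties. It embeds in $S$-equivariant cohomology, and then in the localization at the fixed points.

For general $\cA$, take a nonzero class and a nonzero leading term of it in Lemma \ref{filt}(a). The $H^*(\phi)$-module $H^*(\phi,j_\phi^!\cA)$ is free. So some morphism $j_\phi^!\cA\rightarrow\mathbb{D}_\phi$ keeps this leading term nonzero. Extend it by Lemma \ref{filt}(c). The image of our class in $M^\vee(\mathbb{D}_X)$ is nonzero, by Lemma \ref{filt}(a). Naturality now shows that (\ref{loc}) is injective.

\emph{Step 4. Generation.} Steps 1--3 show that the image contains $\cE^0$. Let $\cN\subset M^\vee$ be the preimage of $\cE^0$. We must show that $\cN=M^\vee$. By Lemma \ref{filt}(a) and (b), it suffices to prove that $\cN(\IC_\phi)$ surjects onto the completion of $H^*(\Phi^{-1}(\phi),\cL)$ for every $\phi$.

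Let $Q$ be an orbit over $\phi$. Its cohomology vanishes unless $\cL|_Q$ is trivial. In the latter case it is generated over $Z_O$ by the fundamental class, since $O$ is regular. By Lemma \ref{filt}(b), it is therefore enough to find, for each such $Q$, a gallery $\Gamma$ with image $\bar\phi$ and a class in $\cN([\Gamma])$ whose direct image on $\Phi^{-1}(\bar\phi)$ is a nonzero multiple of $[\bar Q]$. We use induction on $\dim Q$.

Suppose $Q$ is closed. It contains a point $(y_a,\Lambda(\lambda))$, and $y_a$ normalizes the Borel subgroup $P(\lambda)$. Thus $\theta$ preserves the set of roots $\alpha$ for which $\langle\lambda,\alpha^\vee\rangle$ is a positive integer. Let $\lambda_1$ be the sum of $a$ and a large multiple of the sum of these roots. Then $\lambda_1\in\lambda+X^*$ is $\theta$-fixed and lies in the same integral chamber as $\lambda$ and $\theta\lambda$.

Write $C(\lambda,\lambda')$ for the orbit of $(\Lambda(\lambda),\Lambda(\lambda'))$. For the three weights at hand these orbits are graphs of isomorphisms. We have $\phi=C(\lambda,\lambda_1)C(\lambda_1,\theta\lambda)$. Rotation takes this gallery to $C(\lambda_1,\theta\lambda)C(\theta\lambda,\lambda_1)$, which is a diagonal. By Step 2, $\cN([\phi])=M^\vee([\phi])$, and we take the class of $Q$.

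Suppose $Q$ is not closed. For a simple integral reflection $s$, let $\pi_s$ be the corresponding $\mathbb{P}^1$-fibration of $\mathcal{B}(O)$, and also that of $Y(O)$. Let $\Gamma_s\subset X(O,O)$ consist of the pairs with the same image under $\pi_s$. By \cite{RS}, there are $s$ and an orbit $Q'$ of dimension $\dim Q-1$ such that $Q$ is dense in $\pi_s^{-1}\pi_s(Q')$. Moreover $\phi$ is the Demazure product of $s$, $\Phi(Q')$ and $\theta s$.

The local system $\cL$ is pulled back along $\pi_s$, and $Q\rightarrow\pi_s(Q)$ has connected fibres. So $\cL$ is trivial on $Q'$. Let $\Gamma'$ and $m'$ be a gallery and a class for $Q'$. Apply to $m'$ the morphism from the identity to $[\Gamma_s\Gamma_s]$ given by the triples $(\Lambda,\Lambda',\Lambda)$, and then rotate the first factor. We obtain a class in $\cN([\Gamma_s\Gamma'\,\theta\Gamma_s])$. Its direct image is a nonzero multiple of $\pi_s^*\pi_{s*}[\bar Q']$, hence of $[\bar Q]$.
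\end{proof}

\section{Periods of $p$-adic general linear groups}\label{padic}

\subsection{The two modules}

Put $H=\GL_N(F)$ and $R=\C[[x_1,\dots,x_n]]$. Let $i=(i_1,\dots,i_n)$ run over the orderings of our cuspidal support. We call $i_k$ the \emph{label} of $k$. Put
$$P_i=i_1\nu^{x_1}\times\cdots\times i_n\nu^{x_n},$$
a normalized induced representation with coefficients in $R$. The $P_i$ are projective generators of the category completed over the Bernstein centre. In this section we replace $A$ by the Morita equivalent algebra $\mathrm{End}(\bigoplus P_i)$.

On the dual side, consider the graded flags $0=V^0\subset\cdots\subset V^n=V$ with $V^k/V^{k-1}$ in degree $i_k$. The pairs consisting of such a flag and $u\in X$ with $uV^k\subset V^{k-1}$ form a smooth variety. Let $\cA_i$ be the direct image on $X$ of its dualizing complex.

We use the following known description of $A$ (\cite{BK,He,Ro,VV}, and \cite[Chapter 8]{CG} for the parameters). The algebra $A$ acts faithfully on the Whittaker coinvariants $\bigoplus_iRe_i$. It is generated by $R$, the projections to the summands, and the operators
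$$\psi_k(fe_i)=\begin{cases}(x_k-x_{k+1})^{-1}(s_kf-f)\,e_i&\text{if }i_{k+1}=i_k,\\(x_k-x_{k+1})(s_kf)\,e_{s_ki}&\text{if }i_{k+1}=i_k\nu^{-1},\\(s_kf)\,e_{s_ki}&\text{otherwise.}\end{cases}$$
The algebra generated by $R$ and $\psi_k$ is induced from the Levi subgroup in which the $k$-th and $(k+1)$-st blocks are merged. The same algebra $A$ is the completed Ext algebra of $\bigoplus\cA_i$. There $x_k$ is the Chern class of $V^k/V^{k-1}$, and $\psi_k$ is, up to sign, the correspondence which changes only $V^k$. Under this identification $P_\phi$ corresponds to $\IC_\phi$.

The two modules are now $M=\bigoplus M(i)$ and $M^\vee=\bigoplus M^\vee(i)$. Here $M(i)=(P_i)_H$, and $M^\vee(i)$ is the completed Borel--Moore homology of the variety of triples $(u,b,V^\bullet)$ with $(u,b)\in Y$ and $uV^k\subset V^{k-1}$.

\subsection{A comparison of filtrations}

Call $\bw=(i,w)$ \emph{admissible} if $w\in S_n$ is an involution, $i_{w(k)}=\iota i_k$ for all $k$, and $\epsilon(i_k)=1$ whenever $w(k)=k$. Let $I_w\subset R$ be the prime ideal generated by the $x_k+x_{w(k)}$, and put $R_w=R/I_w$. The symmetric group acts on admissible pairs by $s_k\bw=(s_ki,s_kws_k)$.

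For each $k$, the admissible pairs fall into \emph{$k$-classes} of three types.
\begin{enumerate}
\item $w$ does not preserve $\{k,k+1\}$. The class is $\{\bw,s_k\bw\}$. Its \emph{upper} member is the one with $w(k)>w(k+1)$.
\item $w$ preserves $\{k,k+1\}$ and $i_k\neq i_{k+1}$. The class is $\{\bw,s_k\bw\}$.
\item $w$ preserves $\{k,k+1\}$ and $i_k=i_{k+1}$. The upper member exchanges $k$ and $k+1$. If $\epsilon(i_k)=1$ there is also a lower member, which fixes them.
\end{enumerate}

\begin{lem}\label{mackey}
Let $\cN$ be either $M$ or $M^\vee$.

\emph{(a)} Each $\cN(i)$ is filtered by $R$-submodules, with one subquotient $C_\bw\cong R_w$ for each admissible $\bw=(i,w)$. We call these the \emph{pieces}. There are a function $\ell$ on admissible pairs and submodules $\cN_{\geq\bw}$, such that $\cN_{\geq\bw}$ has quotient $C_\bw$ and its other pieces have larger $\ell$. The function $\ell$ counts the inversions of $w$, with positive weights depending on the labels.

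\emph{(b)} The pieces in a $k$-class form a subquotient stable under $R$ and $\psi_k$. In types 1 and 3 the upper piece is an $R$-submodule of it. We have $\psi_k\cN_{\geq\bw}\subset\cN_{\geq\bw'}$ if $\bw$ is the upper and $\bw'$ the lower member of a class. The same holds if $w$ fixes $k$ and $k+1$ and $\bw'=s_k\bw$.

\emph{(c)} In type 1, $\psi_k$ maps the upper piece bijectively to the lower piece.

\emph{(d)} In type 2, $\psi_k$ is bijective in both directions unless $i_{k+1}=i_k\nu^{\pm1}$. In that case it is bijective in exactly one direction. This direction starts at the member with $i_{k+1}=i_k\nu^{-1}$ if $\epsilon(i_k)=1$, and at the other member if $\epsilon(i_k)=-1$.
\end{lem}

\begin{proof}
We begin with $M$. The $H$-orbits on a partial flag variety of $\GL_N(E)$ are classified by the relative position of a flag and its Galois conjugate. This position is a symmetric matrix of nonnegative integers. The contribution of an orbit to the homology of an induced representation is the homology of a normalized Jacquet module of the inducing representation. It is taken for a product of one general linear group over $F$ for each diagonal entry, and one over $E$ for each pair of off-diagonal entries. No modulus character intervenes (\cite{LR,Ma11,Of}).

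Our inducing representations are projective, up to a flat extension of scalars. Jacquet functors and restriction to closed subgroups preserve projectivity. Hence all higher homology vanishes, and $M(i)$ is filtered by the contributions of the orbits.

By cuspidality only involutions contribute. A $2$-cycle $(k\,l)$ contributes $\C[[x_k,x_l]]/(x_k+x_l)$ if $i_l=\iota i_k$, and zero otherwise. At a fixed point the action of the centre forces $x_k=0$. So it contributes $\C$ if $i_k$ is distinguished, and zero otherwise. Let $M_{\geq\bw}$ come from the functions supported on the orbits whose closure contains the orbit $\bw$. Let $\ell$ be the dimension of the Bruhat cell of the relative position. This is the number of inversions, each weighted by the product of the sizes of the two blocks. We have proved (a).

Now induce in stages, merging the blocks $k$ and $k+1$. The filtration by orbits on the smaller flag variety is stable under $\psi_k$, and its subquotients are given by the $k$-classes. Upper members are open in the fibres of the projection of flag varieties. Lower members, and members fixing $k$ and $k+1$, are closed in these fibres. As the projection is proper, (b) follows.

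In type 1 the subquotient is formed from a cuspidal component of the Jacquet module of $P_{(i_k,i_{k+1})}$. By Bernstein's second adjointness, this component is represented by one of the two projectives with these labels. The open cell corresponds to its identity morphism. Since the morphisms out of this projective have the $R$-basis $1,\psi_k$, we obtain (c).

In type 2, $\psi_k^2=1$ unless $i_{k+1}=i_k\nu^{\pm1}$. In the latter case $w$ exchanges $k$ and $k+1$, and $\psi_k^2=\pm2x_k$ on $R_w$. So exactly one direction is bijective. The subquotient is obtained by extension of scalars from the case $n=2$. There the ordering with $i_2=i_1\nu$ gives the projective cover of the discrete series representation. This representation is distinguished exactly when the map $\psi_1$ into that ordering is not surjective. By Section \ref{spaces}, this happens exactly when $\epsilon=-1$. This proves (d).

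We turn to $M^\vee$. A pair $(b,V^\bullet)$ has a graded basis $v_1,\dots,v_n$, adapted to the flag, such that $b(v_k,v_l)\neq0$ exactly when $l=w(k)$. This classifies the orbits of pairs by the admissible $w$. The reductive part of the stabilizer is $\{t\in(\C^\times)^n:t_kt_{w(k)}=1\}$, and its completed cohomology is $R_w$.

Over such an orbit the triples form a vector bundle. Its coordinates are the matrix entries $u_{kl}$ with
$$k<l,\qquad w(k)>w(l),\qquad i_k=i_l\nu^{-1},$$
subject to skew-adjointness, which relates $u_{kl}$ to $u_{w(l)w(k)}$. The entry with $l=w(k)$ survives exactly when $\epsilon(i_k)=-1$. The homology of this stratum is even, and is free over $R_w$ on the fundamental class. Let $M^\vee_{\geq\bw}$ consist of the classes supported over the closure of the orbit, and let $\ell$ be the length of $w$. This proves (a). Filtering instead by the orbits of the pairs with $V^k$ omitted proves (b).

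Consider type 1. If $i_k=i_{k+1}$, the two strata form a $\mathbb{P}^1$-bundle in which the upper stratum is a section. So $\psi_k$ sends its fundamental class to that of the bundle. If $i_k=i_{k+1}\nu^{-1}$, then $\psi_k$ intersects with the locus $u_{k,k+1}=0$. As $u_{k,k+1}$ is a coordinate on the upper stratum, the intersection is transverse and equals the lower stratum. In the remaining cases the two strata coincide and $\psi_k$ is a direct image. This proves (c).

For (d), suppose $i_{k+1}=i_k\nu^{\pm1}$. If $\epsilon=1$, the two strata coincide. The map from the member with $i_{k+1}=i_k\nu^{-1}$ is a direct image, so it is bijective. If $\epsilon=-1$, the map from the other member is a transverse intersection as above, so it is bijective.
\end{proof}

\subsection{A comparison of lattices}

\begin{prop}\label{padicprop}
The $A$-modules $M$ and $M^\vee$ are isomorphic.
\end{prop}

\begin{proof}
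We use only Lemma \ref{mackey}. Let $\cN$ be either module, and suppose that admissible pairs exist, since otherwise both modules vanish. Call $\bw$ \emph{minimal} if the fixed points of $w$ have distinct labels. These labels are then the $\iota$-fixed labels of odd multiplicity. The minimal pairs form a single $S_n$-orbit. Call $\bw$ \emph{standard} if it is minimal, the fixed points of $w$ form an interval, and $w(k)=n+1-k$ outside that interval.

\emph{Step 1. Only minimal pairs give associated primes.} The associated primes of $\cN(i)$ are among the $I_w$. Define $\varphi_k=1+(x_k-x_{k+1})\psi_k$ when $i_k=i_{k+1}$, and $\varphi_k=\psi_k$ otherwise. Then $\varphi_kf=(s_kf)\varphi_k$ for $f\in R$. The square $\varphi_k^2$ is $1$ or $\pm(x_k-x_{k+1})$. It does not lie in $I_w$, because two fixed points cannot have distinct labels on the same line. So if $\bw$ gives an associated prime, then so does $s_k\bw$.

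If some non-minimal pair gives an associated prime, we may thus assume that $w$ fixes $k$ and $k+1$ and that $i_k=i_{k+1}$. Consider the $I_w$-power torsion in the localization of $\cN(i)$ at $I_w$. It has length one, by Lemma \ref{mackey}(a). It is also a module over the algebra $\mathrm{End}_{R^{s_k}}(R)$ generated by $R$ and $\psi_k$. It is therefore extended from $R^{s_k}$. Since $s_k$ acts trivially on $R_w$, its length is even. This is a contradiction.

Consequently $\cN$ embeds in
$$\cN_{\mathrm{gen}}=\bigoplus_{\bw\text{ minimal}}\cN_\bw,\qquad\cN_\bw=\cN(i)_{I_w}.$$
Each $\cN_\bw$ is one-dimensional over the fraction field of $R_w$, and contains the lattice $C_\bw$. The formulas for the $\psi_k$ can be solved for the $s_k$ on $\cN_{\mathrm{gen}}$. They define a semilinear action of $S_n$, which together with $R$ determines the action of $A$.

\emph{Step 2. The standard pieces generate.} A standard pair maximizes $\ell$ for its $i$. Indeed, its only non-inversions are among its fixed points, whose labels occur among the fixed points of every admissible involution. So its piece is a submodule of $\cN(i)$.

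Suppose $\bw$ is not standard. If $w(k)<w(k+1)$ for some $k$ such that $k$ and $k+1$ are not both fixed, then $\bw$ is a lower member of type 1. If there is no such $k$, then the fixed points form an interval and $w$ reverses the remaining points. Two fixed points then have the same label. Exchanging adjacent fixed points with distinct labels preserves $\ell$ and is induced by an invertible $\psi_k$. After such exchanges $\bw$ is a lower member of type 3.

In both types $\psi_k$ carries the upper piece onto the lower one. For type 1 this is Lemma \ref{mackey}(c). For type 3, divide the subquotient of Lemma \ref{mackey}(b) by the submodule which the upper piece generates under $R$ and $\psi_k$. The quotient is killed by $x_k$ and $x_{k+1}$. It vanishes because
\begin{equation}\label{nil}
x_{k+1}\psi_k-\psi_kx_k=1.
\end{equation}
Descending induction on $\ell$, using Lemma \ref{mackey}(b), now shows that the standard pieces generate $\cN$ over $A$.

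\emph{Step 3. The action on the lattices.} Suppose $\bw$ is minimal. In types 1 and 2, Lemma \ref{mackey}(c) and (d) give
$$s_kC_\bw=f\,C_{s_k\bw},$$
where $f$ is $1$ or $(x_k-x_{k+1})^{\pm1}$. The factor $f$ is the same for both modules.

In type 3 the pair $\bw$ is upper and $s_k\bw=\bw$. Work in the subquotient given by its class, and let $m$ generate $C_\bw$. Then $s_km-m=2x_k\psi_km$ lies in $C_\bw$. So $s_km=cm$ with $c\in R_w$, and $s_k^2=1$ forces $c\equiv\pm1$ modulo $x_k$.

If $\epsilon(i_k)=-1$, then $\psi_km\in C_\bw$, and so $c\equiv1$. If $\epsilon(i_k)=1$, then $c\equiv-1$. For otherwise we could average and assume $s_km=m$. Then $\psi_km$ would be killed by $x_k$ and by $\psi_k$, and so would vanish by (\ref{nil}). But it generates the lower piece, by Step 2. The sign is thus the same for both modules.

We need one more sign. Suppose that $i_k=i_{k+1}$, $k+1<l$, $w(k)=l+1$ and $w(k+1)=l$. Then $s_ks_l$ fixes $\bw$, and $\bw'=s_k\bw$ equals $s_l\bw$. Put $\alpha=x_k-x_{k+1}$, and localize $\cN(i)$ at the prime $I_w+(\alpha)$. This localization is stable under $\psi_k$ and $\psi_l$. Only the pieces $\bw$ and $\bw'$ survive in it, and the first is a submodule. So its intersection with $\cN_\bw$ is generated by a generator $m$ of $C_\bw$.

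The element $x_l-x_{l+1}$ acts as $\alpha$ on $\cN_\bw$ and as $-\alpha$ on $\cN_{\bw'}$. Therefore
$$\psi_km-\psi_lm=\alpha^{-1}(s_km+s_lm).$$
Applying $s_k$, we find that $\alpha^{-1}(m+s_ks_lm)$ is a multiple of $m$ in the localization. Hence $s_ks_lm\equiv-m$ modulo $\alpha$, for both modules.

\emph{Step 4. The isomorphism.} For minimal $\bw$, consider the free $R_w$-module of rank one consisting of the maps from the lattice $C_\bw$ of $M$ to the lattice $C_\bw$ of $M^\vee$. By Step 3, $S_n$ permutes these modules semilinearly.

The stabilizer of $\bw$ is generated by two kinds of elements. The first are the $2$-cycles of $w$ with equal labels. The second are the products $(k\,k')(w(k)\,w(k'))$ with $i_k=i_{k'}$, where $k$ and $k'$ lie in different $2$-cycles. After moving $\bw$ in its orbit, these are the elements $s_k$ and $s_ks_l$ of Step 3. The signs computed there agree for the two modules. So the stabilizer acts trivially on the fibre of our module at the maximal ideal.

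Averaging a generator therefore gives an invariant generator. Its translates define an $S_n$-equivariant isomorphism $M_{\mathrm{gen}}\cong M^\vee_{\mathrm{gen}}$, linear over $R$, which matches all of the lattices $C_\bw$. It is $A$-linear by Step 1. By Step 2 it carries $M$ onto $M^\vee$.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{functor}}\label{final}

Over $\mathbb{R}$, the isomorphism $M\cong M^\vee$ follows from Theorem \ref{soergel} and Propositions \ref{autprop} and \ref{specprop}. If the right infinitesimal character is not the $\theta$-conjugate of the left one, then both modules are zero. Over a $p$-adic field, the isomorphism is Proposition \ref{padicprop}.

Let $\pi$ have finite length, and resolve it by finite sums of the $P_\phi$. These are acyclic for coinvariants. Over $\mathbb{R}$ this follows from Lemma \ref{dist}(a) and the flatness of completion. Over a $p$-adic field it was shown in the proof of Lemma \ref{mackey}. The $j$-th homology of $\pi$, twisted by $\omega$ and summed over the strong real forms in the real case, is therefore
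$$\mathrm{Tor}^A_j\bigl(\Hom({\textstyle\bigoplus}P_\phi,\pi),M\bigr).$$
The Ext groups are the duals of these homology groups. This proves Theorem \ref{functor}.

If $\pi$ is irreducible, then $\Hom(\bigoplus P_\phi,\pi)$ is the simple module attached to its parameter $\phi$. The dimension of the Tor group is then the multiplicity of the corresponding projective module in the $j$-th term of the minimal resolution of $M^\vee$. By Lemma \ref{weights}, this multiplicity is $m_j(\phi)$. This proves Theorem \ref{main}. \qed

\medskip

The first consequence in the introduction is immediate from the definition of $\Phi$. For the second, suppose $\phi$ is an open orbit in the real case, and let $L$ be the centralizer of the parameter. The number $m_j(\phi)$ depends only on $\cF|_\phi$, and the proof of Lemma \ref{weights} applies to this orbit by itself. By Lemma \ref{filt}(a),
$$m_j(\phi)=\sum_{\tilde\phi}\dim\mathrm{Tor}_j^{H^*(BL)}\bigl(H^*(BK_{\tilde\phi},\cL),\C\bigr).$$
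Here $\tilde\phi$ runs over the classes of parameters of $G^{\mathrm{op}}$ with base change $\phi$, and $K_{\tilde\phi}$ is the centralizer of $\tilde\phi$. For $z=1$ and $j=0$, each term is the length of the fibre at the origin of $\fk_{\tilde\phi}/\!/K_{\tilde\phi}\rightarrow\mathfrak{l}/\!/L$. This is the local degree of base change at $\tilde\phi$.

\end{document}
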